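# A construction of sum-of-squares certificates and the convergence rate of the Lasserre hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lasserre hierarchy approximates the minimum of a polynomial on a compact semialgebraic set by semidefinite programs of increasing order $r$. Its worst-case rate of convergence has been an open problem, even for the sphere, the ball and the hypercube. We determine this rate by using a linear system like that of quadratic optimization-free (QO-free) methods to construct certificates. If the linear independence constraint qualification holds at the global minimizers, the error is $O(r^{-4})$, with no strict complementarity or second-order condition. Under the Mangasarian–Fromovitz condition the error is $O(r^{-2})$. Both rates are attained. A separate argument gives $O(r^{-2}\log^6r)$ for every Archimedean problem, so the exponent does not depend on a Łojasiewicz exponent.

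**Keywords:** Polynomial optimization, Lasserre hierarchy, QO-free method, Putinar's Positivstellensatz, Convergence rate.

## 1 Introduction

The subject of this paper is the polynomial optimization problem

$$
\begin{aligned}
f^*=\min_{x\in\mathbb R^n}\ & f(x)\\
\text{s.t. }\ & g_i(x)\ge0,\quad i\in\mathcal I=\{1,\dots,m\},\\
& g_i(x)=0,\quad i\in\mathcal E=\{m+1,\dots,m+\ell\},
\end{aligned}\tag{P}
$$

where $f$ and the $g_i$ are real polynomials and the feasible set $K$ is nonempty and compact. Examples include the maximum cut problem, optimal power flow and best rank-one approximation of tensors. Lasserre [1] introduced semidefinite relaxations of (P) whose values $f_r$ increase to $f^*$ under an Archimedean condition, by Putinar's theorem [2]. The order of the error $f^*-f_r$ governs the cost of reaching a given accuracy. Finding that order is a central question about the hierarchy; see the survey [3].

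Suppose that the linear independence constraint qualification (LICQ), strict complementarity and the second-order sufficient condition hold at every global minimizer. Then the hierarchy converges finitely, as Nie [4] proved. Without the last two conditions this can fail, and rates have been sought in two settings.

The first setting is that of special sets. In 2021, Fang and Fawzi [5] proved the rate $O(r^{-2})$ on the sphere. Slot [6] obtained it on the ball. For the stronger hierarchy that uses products of constraints, the same rate holds on the simplex [6] and the hypercube [7]. In 2024, Baldi and Slot [8] proved $O(r^{-1})$ for the standard hierarchy on the hypercube, together with a lower bound of order $r^{-8}$. Gribling, de Klerk and Vera [9] improved the upper bound to $O(r^{-2}\log^3r)$.

The second setting is that of general sets. In 1996, Stengle [10] gave a degenerate univariate problem whose error is at least of order $r^{-2}$. In 2007, Nie and Schweighofer [11] proved a logarithmic rate. In 2023, Baldi and Mourrain [12] proved a polynomial rate, which was improved in [13], giving $O(r^{-1/10})$ under LICQ. Tran and Toh [14] obtained $O(r^{-1})$ under LICQ for the hierarchy with products. Heijmans-Kuryatnikova, Vera and Zuluaga [15] improved the general bounds by lifting the problem to a hypercube. Without a constraint qualification, the exponents in [12–15] depend on a Łojasiewicz exponent of the constraints and can be arbitrarily small.

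Thus, as far as we know, no rate beyond $r^{-2}$ valid for all objectives has been established on the standard sets, and no matching lower bound is known for them. We prove the following.

- If LICQ holds at the global minimizers, then $f^*-f_r=O(r^{-4})$. This order is attained on the sphere, the ball and the hypercube.
- If the Mangasarian–Fromovitz constraint qualification (MFCQ) holds at the global minimizers, then $f^*-f_r=O(r^{-2})$. This order is also attained.
- For every Archimedean problem, $f^*-f_r=O(r^{-2}\log^6r)$.

One step of our construction resembles the QO-free method of Tang, He, Huang, Jian and Li [16], which builds on [17, 18]. That method obtains multipliers from a linear system, without an inequality-constrained subproblem, and removes constraint residuals by a least squares correction. For us, the benefit is that such multipliers depend smoothly on the point, even where strict complementarity fails. Together with the correction, they turn (P) into a statement about one nonnegative smooth function on a cube. This function is Fletcher's exact penalty [19] for the slack formulation; see also Glad and Polak [20].

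Several other ingredients come from earlier work. We decompose the function into squares by a multiscale, symmetric version of the argument of Fefferman and Phong [21]. Approximating smooth square roots by polynomials was used by Bach and Rudi [22] for nondegenerate minimizers. The lift to a cube with a quadratic penalty appears in [15]. The third result uses Newman's rational approximation [23], and the lower bounds follow [8, 10] in relying on Bernstein–Markov inequalities.

Section 2 collects preliminaries, and Section 3 constructs the certificate. Sections 4 and 5 establish the rates with and without constraint qualifications. Section 6 gives the lower bounds, and Section 7 concludes. The longer proofs of lemmas are in the appendices.

## 2 Preliminaries

### 2.1 Notations and sums of squares

Let $Q_r$ be the set of polynomials

$$
\sigma_0+\sum_{i\in\mathcal I}\sigma_ig_i+\sum_{i\in\mathcal E}p_ig_i,
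$$

where the $\sigma_i$ are sums of squares (SOS), the $p_i$ are polynomials, and every summand has degree at most $2r$. Then

$$f_r=\sup\{t\mid f-t\in Q_r\}.$$

Put $Q=\bigcup_rQ_r$, and write $p\succeq q$ if $p-q\in Q$. The cone $Q$ is closed under multiplication by SOS polynomials. The letter $C$ denotes constants that may depend on the problem but never on $r$.

**Assumption 2.1.** The cone $Q$ is Archimedean, that is, $R-\|x\|^2\succeq0$ for some $R>0$.

Under this assumption, every polynomial $p$ satisfies $M\succeq p$ for some constant $M$ [24, Ch. 5]. Rescaling $x$ and the $g_i$ does not change $f_r$. For the upper bounds we may therefore assume $1\succeq x_j^2$ and $1\succeq g_i$. This gives

$$
1-x_j^2\succeq0,\qquad g_i(1-g_i)=g_i(1-g_i)^2+g_i^2(1-g_i)\succeq0,\quad i\in\mathcal I. \tag{2.1}
$$

LICQ holds at $x\in K$ if the gradients of the constraints vanishing at $x$ are linearly independent. MFCQ holds if the equality gradients are independent and some direction orthogonal to them has positive inner product with every active inequality gradient.

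We use three classical facts; see [24, 25]. Let $\Omega=[-1,1]^N$, with supremum norm $\|\cdot\|_\Omega$.

**(F1) Markov–Lukács theorem.** A univariate polynomial $u\ge0$ on $[a,b]$ can be written $u=\sigma+\sigma'(t-a)(b-t)$, with $\sigma,\sigma'$ SOS and both summands of degree at most $2\lceil\deg u/2\rceil$. Hence, if $(p-a)(b-p)\succeq0$ for a fixed polynomial $p$, then $u(p)\succeq0$ with a certificate of degree $O(1+\deg u)$.

**(F2) Jackson's theorem.** There are linear operators $\Pi_d$, with values in the polynomials of degree at most $d$ in each variable, such that

$$\|u-\Pi_du\|_\Omega\le C_Nd^{-5}\max_{|\beta|\le5}\|\partial^\beta u\|_\Omega .$$

They preserve evenness and oddness in each variable. One may take tensor products of de la Vallée Poussin means of Chebyshev series.

**(F3) Bernstein's inequality.** A trigonometric polynomial $u$ of degree at most $d$ in each variable satisfies $\sup|\partial^\beta u|\le d^{|\beta|}\sup|u|$.

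Facts (F2) and (F3) hold with the same constants for vector-valued $u$ and the Euclidean norm: apply them to $\langle u,e\rangle$ for unit vectors $e$.

### 2.2 Brief review of the QO-free method in [16]

In Euclidean space and with our signs, the first linear system in [16] has the form

$$
H\eta-\sum_i\lambda_i\nabla g_i(x)=-\nabla f(x),\qquad
\alpha_i\langle\nabla g_i(x),\eta\rangle+\beta_i\lambda_i=0\quad\text{for all }i. \tag{2.2}
$$

Here $H$ is positive definite and the weights $\alpha_i,\beta_i$ are nonnegative. A small ratio $\beta_i/\alpha_i$ makes constraint $i$ act as an equality, and a large ratio makes its multiplier small. No active set has to be selected. Once a trial point is known, a linear least squares problem supplies a correction that cancels the residuals of the nearly active constraints up to higher-order terms.

## 3 The certificate

### 3.1 Description of the construction

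Let $N=n+m$ and $z=(x,s)\in\mathbb R^n\times\mathbb R^m$, and put $s_i=0$ for $i\in\mathcal E$. Define

$$
c_i(z)=g_i(x)-s_i^2\quad(i\in\mathcal I\cup\mathcal E),\qquad V=\{z\mid c(z)=0\}.
$$

The set $V$ is compact and projects onto $K$. Let $J=J(z)$ be the Jacobian of $c$, and regard $f$ as a function of $z$.

We take $H=I$, $\alpha_i=1$ and $\beta_i=4s_i^2$ in (2.2). Eliminating $\eta$ gives

$$
JJ^\top\lambda=J\nabla f. \tag{3.1}
$$

The least squares correction at $z$ is the shortest vector $w$ with $c(z)+Jw=0$. When $JJ^\top$ is nonsingular, it is obtained from the same operator:

$$
w=-J^\top(JJ^\top)^{-1}c(z),\qquad \langle\nabla f,w\rangle=-\lambda^\top c(z). \tag{3.2}
$$

Call a function *admissible* if it is even in every $s_i$, or odd in one $s_i$ and even in the others. If a polynomial $R(z)$ is even in every $s_i$, let $R^\flat(x)$ be the result of substituting $g_i(x)$ for $s_i^2$. For an admissible polynomial $P$, the polynomial $(P^2)^\flat$ is a square, or a square times a single $g_i$. Thus $(P^2)^\flat\succeq0$.

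The construction has four steps.

1. Use (3.1) to form a smooth nonnegative function $F$ that equals $f-f^*$ on $V$.
2. Write $F$ as a sum of squares of admissible smooth functions.
3. Approximate these functions and the multipliers by polynomials.
4. Absorb the residual into a small constant, and substitute $s_i^2=g_i(x)$.

### 3.2 Well-definedness of the construction

Let $V^*$ be the compact set of points of $V$ that lie over global minimizers.

**Lemma 3.1.** *If $z=(x,s)\in V$ and LICQ holds at $x$, then $JJ^\top$ is nonsingular at $z$.*

*Proof.* We have $v^\top JJ^\top v=\|\sum_iv_i\nabla g_i(x)\|^2+4\sum_is_i^2v_i^2$. If this vanishes, then $v$ is supported on the active constraints, and LICQ gives $v=0$. ∎

Suppose that LICQ holds at all global minimizers. Then $\Delta=\det(JJ^\top)$ has a positive minimum $\Delta_0$ on $V^*$. Choose a smooth function $\omega$ on $\mathbb R$ with $\omega(t)=1/t$ for $t\ge\Delta_0/2$, and set

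$$\lambda(z)=\omega(\Delta(z))\operatorname{adj}(JJ^\top)\,J\nabla f .$$

This map is smooth on $\mathbb R^N$ and even in every $s_i$. It solves (3.1) near $V^*$.

**Proposition 3.1.** *Suppose that LICQ holds at all global minimizers. For sufficiently large $\rho$,*

$$
F(z):=f(x)-f^*-\lambda(z)^\top c(z)+\rho\|c(z)\|^2\ge0\quad\text{on }2\Omega .
$$

*If LICQ holds on all of $K$, then $\omega$ and $\rho$ can be chosen uniformly for $f$ in a bounded set of polynomials of bounded degree.*

*Proof.* By compactness, it suffices to show that each $\bar z\in2\Omega$ has a neighborhood on which $F\ge0$ for all large $\rho$. This is clear if $c(\bar z)\ne0$, or if $\bar z\in V\setminus V^*$.

Let $\bar z\in V^*$. Since $J(\bar z)$ has full row rank, $\operatorname{dist}(z,V)\le C\|c(z)\|$ near $\bar z$. For $z$ near $\bar z$, the correction (3.2) satisfies

$$\|w\|\le C\|c(z)\|,\qquad \|c(z+w)\|\le C\|c(z)\|^2 .$$

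Hence there is $z'\in V$ with $\|z'-z-w\|\le C\|c(z)\|^2$. Taylor's formula and (3.2) give

$$
f^*\le f(z')\le f(z)-\lambda(z)^\top c(z)+C\|c(z)\|^2 .
$$

So $F\ge0$ near $\bar z$ once $\rho\ge C$.

If LICQ holds on $K$, define $\Delta_0$ as the minimum over $V$, and apply the last argument at every point of $V$. Its constants are uniform in $f$. ∎

The next two lemmas carry out steps 2 and 4. They are proved in Appendix A. In the first, any subset of the variables may play the role of $s$.

**Lemma 3.2.** *Let $\mathcal F$ be a family of nonnegative $C^\infty$ functions on $\mathbb R^N$ that are even in every $s_i$. Suppose that their supports lie in a common compact set and that their derivatives of each order are uniformly bounded. Then there is $C$ such that every $F\in\mathcal F$ can be written*

$$
F=\sum_{l=0}^\infty\|G_l\|^2,\qquad \sup\|\partial^\beta G_l\|\le C\,2^{l(|\beta|-2)}\quad(|\beta|\le5), \tag{3.3}
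$$

*where each $G_l$ is a smooth map with finitely many components, all admissible.*

**Lemma 3.3.** *Let $R(u)$ have degree at most $d\ge1$ in each of $N$ variables, with $\|R\|_\Omega\le\varepsilon$. Then*

$$6^N\varepsilon+R=\sigma_0+\sum_{j=1}^N\sigma_j(1-u_j^2),$$

*where the $\sigma_j$ are SOS and every summand has degree at most $6Nd$.*

The factor $6^N$ does not depend on $d$. This is why no logarithm appears in Section 4.

**Proposition 3.2.** *Suppose that Assumption 2.1 holds. Consider a family of pairs $(p,\mu)$ with the following properties:*

*(a) $p(x)$ is a polynomial with uniformly bounded degree and coefficients;*

*(b) $\mu(z)$ is smooth and even in every $s_i$, and its derivatives of each order are uniformly bounded on $2\Omega$;*

*(c) $F:=p+\mu^\top c\ge0$ on $2\Omega$.*

*Then there are $C$ and $r_0$ such that $p+Cr^{-4}\in Q_r$ for all pairs in the family and all $r\ge r_0$.*

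*Proof.* Multiply $F$ by a fixed nonnegative cutoff that is even in each variable, equals one on $\Omega$, and is supported in the interior of $2\Omega$. Lemma 3.2 then gives (3.3) on $\Omega$.

Let $d$ exceed the degrees of $p$ and $c$. For $2^l\le d$, put $P_l=\Pi_dG_l$. Its components are admissible, and (F2) gives

$$\|G_l-P_l\|_\Omega\le Cd^{-5}2^{3l}\le C2^{-2l}.$$

Since $\|G_l\|\le C2^{-2l}$, it follows that $\big|\|G_l\|^2-\|P_l\|^2\big|\le C2^ld^{-5}$ on $\Omega$. Therefore $\Sigma=\sum_{2^l\le d}\|P_l\|^2$ satisfies

$$
\|F-\Sigma\|_\Omega\le C\sum_{2^l\le d}2^ld^{-5}+C\sum_{2^l>d}2^{-4l}\le Cd^{-4}.
$$

Let $\tilde\mu=\Pi_d\mu$, and consider the polynomial

$$R=p+\tilde\mu^\top c-\Sigma=(F-\Sigma)+(\tilde\mu-\mu)^\top c .$$

It is even in every $s_i$, has degree at most $2d$ in each variable, and satisfies $\|R\|_\Omega\le Cd^{-4}$. The same degree and norm bounds hold when $R$ is written in the variables $u=(x,2s_1^2-1,\dots,2s_m^2-1)$, which range over $\Omega$.

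Apply Lemma 3.3 in these variables and substitute $s_i^2=g_i(x)$. Each factor $1-u_j^2$ becomes $1-x_j^2$ or $4g_i(1-g_i)$. By (2.1), we obtain $Cd^{-4}+R^\flat\succeq0$.

Finally, $c_i^\flat=0$ for $i\in\mathcal I$, so

$$
p+Cd^{-4}=\Sigma^\flat+(Cd^{-4}+R^\flat)-\sum_{i\in\mathcal E}\tilde\mu_i^\flat g_i .
$$

Every term on the right lies in $Q_{C_1d}$, for a constant $C_1$ common to the family. Taking $d=\lfloor r/C_1\rfloor$ completes the proof. ∎

## 4 Convergence under constraint qualifications

We can now prove the main result.

**Theorem 4.1.** *Suppose that Assumption 2.1 holds and that LICQ holds at every global minimizer of (P). Then*

$$f^*-f_r=O(r^{-4}).$$

*If LICQ holds on all of $K$, then for each $D$ there are $C$ and $r_0$ such that $f^*-f_r\le C\|f\|r^{-4}$ for all $f$ of degree at most $D$ and all $r\ge r_0$. Here $\|f\|$ is the largest absolute value of a coefficient.*

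*Proof.* By Proposition 3.1, the pair $p=f-f^*$, $\mu=\rho c-\lambda$ satisfies the hypotheses of Proposition 3.2. Hence $f-f^*+Cr^{-4}\in Q_r$ for large $r$.

For the second statement, normalize $\|f\|=1$. The multiplier $\lambda$ is linear in $f$, and $\omega$ and $\rho$ can be chosen uniformly. The resulting pairs thus form one family in the sense of Proposition 3.2. ∎

**Remark 4.1.** (i) The second statement covers the sphere, the ball, the hypercube, the simplex, the Stiefel manifold and products of these, with their usual nonredundant descriptions.

(ii) The smoothness of the QO-free multiplier is what allows $\mu$ to be approximated with error $O(d^{-4})$. Multipliers of a quadratic subproblem with inequality constraints are in general only Lipschitz where strict complementarity fails.

Under MFCQ, the operator in (3.1) may be singular. We then omit the multiplier and let the penalty parameter grow.

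**Theorem 4.2.** *Suppose that Assumption 2.1 holds and that MFCQ holds at every global minimizer. Then $f^*-f_r=O(r^{-2})$.*

*Proof.* Let $v(x)$ be the largest constraint violation at $x$. Under MFCQ, $\operatorname{dist}(x,K)\le Cv(x)$ near each global minimizer [26]. Near any other feasible point we have $f>f^*$, and near an infeasible point $v$ is bounded away from zero. By compactness, there is $L$ such that

$$f(x)-f^*\ge-Lv(x)\ge-L\|c(z)\|\quad\text{on }2\Omega .$$

For $\rho\ge1$, the pairs

$$p=\rho^{-1}\Big(f-f^*+\frac{L^2}{4\rho}\Big),\qquad\mu=c$$

therefore satisfy the hypotheses of Proposition 3.2. It follows that $f^*-f_r\le L^2/(4\rho)+C\rho r^{-4}$ for $r\ge r_0$. Take $\rho=r^2$. ∎

## 5 Convergence without constraint qualifications

In this section only Assumption 2.1 is imposed. Let $T$ be the set of finite sums of terms $\sigma\prod_{i\in S}g_i$, with $\sigma$ SOS and $S\subseteq\mathcal I$, and of polynomial multiples of the equality constraints. It contains $Q$ and is closed under products.

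The Krivine–Stengle Positivstellensatz [24, Ch. 2] states that if $f\ge0$ on $K$, then

$$
pf=f^{2k}+q\quad\text{for some }p,q\in T\text{ and some integer }k\ge1. \tag{5.1}
$$

The following lemma, proved in Appendix B, moves elements of $T$ into $Q$ at the price of a denominator of small degree.

**Lemma 5.1.** *For each integer $\nu\ge3$, there are a square $D_\nu\in\mathbb R[x]$ and a number $M_\nu\ge1$, with $\log M_\nu=O(\nu^3)$, such that*

*(i) $M_\nu\succeq D_\nu\succeq1$;*

*(ii) for each $h\in T$ there is $C_h$, independent of $\nu$, with $D_\nu(h+C_h2^{-\nu})\succeq0$.*

*The degrees of $D_\nu$ and of these certificates are $O(\nu^2)$.*

**Theorem 5.1.** *Under Assumption 2.1, $f^*-f_r=O(r^{-2}\log^6r)$.*

*Proof.* After shifting and scaling $f$, assume $f^*=0$ and $1/4\succeq f^2$. By (F1), polynomial inequalities on $[-1/2,1/2]$ can then be applied to $f$. Fix an identity (5.1). Choose $C_0\ge1$ such that $C_0\succeq p$ and Lemma 5.1(ii) holds with $C_h=C_0$ for $h=p$, $p(1-f^2)$ and $q$.

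Given $\varepsilon\in(0,1/2)$, put $\gamma=(\varepsilon/2)^{2k}$. Choose $\nu\ge3$, with $\nu=O(\log(1/\varepsilon))$, such that $\zeta:=C_02^{-\nu}\le\gamma/4$. Write $D=D_\nu$ and

$$\tau=\frac{\varepsilon\gamma}{8C_0M_\nu}.$$

Let $\phi$ be $\sqrt\tau$ times a Chebyshev polynomial of the interval $[-\varepsilon/2,1]$, of the least degree for which

$$
\phi^2\le\tau\ \text{ on }[-\varepsilon/2,1],\qquad \phi^2\ge1\ \text{ on }[-1,-\varepsilon].
$$

The growth of Chebyshev polynomials outside their interval gives

$$\deg\phi=O\big(\varepsilon^{-1/2}\log(1/\tau)\big)=O\big(\varepsilon^{-1/2}\log^3(1/\varepsilon)\big).$$

The polynomial $\tau-t\phi(t)^2$ is nonnegative on $[-1,1]$, so it equals $\sigma+\sigma'(1-t^2)$ with $\sigma,\sigma'$ SOS. On $[-1/2,1/2]$ we have

$$\sigma+\sigma'\le\tfrac43(\tau-t\phi^2)\le2\tau+\phi^2 .$$

Multiply the three relations

$$D(p+\zeta)\succeq0,\qquad D\big(p(1-f^2)+\zeta\big)\succeq0,\qquad D(q+\zeta)\succeq0$$

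by $\sigma(f)$, $\sigma'(f)$ and $\phi(f)^2$, respectively, and add them. Using (5.1), we get

$$
D\big[\tau p-f^{2k}\phi(f)^2+\zeta\big(2\tau+2\phi(f)^2\big)\big]\succeq0 .
$$

Since $C_0\succeq p$ and $\zeta\le\gamma/4\le C_0$, this yields

$$
D\big[3C_0\tau-(f^{2k}-\gamma/2)\phi(f)^2\big]\succeq0 . \tag{5.2}
$$

On $[-1/2,1/2]$ we have

$$(t^{2k}-\gamma/2)\phi(t)^2\ge(\gamma/2)\phi(t)^2-\tau .$$

Indeed, $t^{2k}\ge\gamma$ when $|t|\ge\varepsilon/2$, and $\gamma\phi^2\le\tau$ otherwise. Combining this with (5.2) and Lemma 5.1(i) gives

$$
4C_0\tau M_\nu\succeq4C_0\tau D\succeq(\gamma/2)D\phi(f)^2\succeq(\gamma/2)\phi(f)^2 .
$$

By the choice of $\tau$, this says $\varepsilon\succeq\phi(f)^2$.

Finally, $t+\varepsilon+\phi(t)^2\ge0$ on $[-1/2,1/2]$. Hence $f+2\varepsilon\succeq0$. Every certificate used has degree

$$O(\nu^2+\deg\phi)=O\big(\varepsilon^{-1/2}\log^3(1/\varepsilon)\big).$$

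Taking $\varepsilon=Cr^{-2}\log^6r$ with $C$ large proves the theorem. ∎

## 6 Lower bounds

The lower bounds rest on the following lemma, proved in Appendix C. For a smooth map $P$, let $P^{[j]}$ be the homogeneous part of degree $j$ of its Taylor series at the origin.

**Lemma 6.1.** *Let $\Phi$ be a trigonometric polynomial that vanishes to order at least $2k$ at the origin, where $k\ge1$. Suppose that, along a sequence $d\to\infty$,*

$$\Phi+\varepsilon_d=\|P_d\|^2,\qquad 0\le\varepsilon_d=o(d^{-2k}),$$

*where $P_d$ is a vector of trigonometric polynomials of degree at most $d$ in each variable. Then $\|P_d^{[k]}\|^2\to\Phi^{[2k]}$ coefficientwise.*

We use the Choi–Lam form [27]

$$
\mathsf q(x)=x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2+x_4^4-4x_1x_2x_3x_4,
$$

which is nonnegative but not SOS.

**Theorem 6.1.** *In each of the following cases, $f^*-f_r\ge c\,r^{-4}$ for some $c>0$ and all large $r$:*

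*(i) $n\ge4$, $\mathcal E=\emptyset$, there is $\bar x$ with $g_i(\bar x)>0$ for all $i$, and $f(x)=\mathsf q(x-\bar x)$;*

*(ii) $K$ is the sphere $1-\|x\|^2=0$, $n\ge5$, and $f=\mathsf q$;*

*(iii) $K$ is the hypercube given by $1-x_j^2\ge0$, $n\ge2$, and $f=(1-x_1^2)(1-x_2^2)$.*

*Moreover, there is an Archimedean problem in three variables that satisfies MFCQ at every global minimizer and has $f^*-f_r\ge c\,r^{-2}$ for all large $r$.*

*Proof.* In every case $f^*=0$. If the asserted bound fails, then $f+\varepsilon_r\in Q_r$ along a subsequence, with $0<\varepsilon_r=o(r^{-2k})$. Here $k=2$ in (i)–(iii), and $k=1$ in the last statement.

We substitute a trigonometric polynomial map $x(\theta)$ for which the equality constraints vanish and each inequality constraint is a sum of squares of trigonometric polynomials. Lemma 6.1 then applies to $\Phi=f(x(\theta))$, with $d=O(r)$.

(i) Take $x(\theta)=\bar x+t(\sin\theta_1,\dots,\sin\theta_4,0,\dots,0)$ with $t>0$ small. Each $g_i(x(\theta))$ is a positive constant plus a trigonometric polynomial of bounded degree with coefficients $O(t)$. It is a sum of squares, because $1\pm\cos\langle a,\theta\rangle$ and $1\pm\sin\langle a,\theta\rangle$ are sums of squares for integer vectors $a$. Lemma 6.1 shows that $t^4\mathsf q$ is a limit of SOS quartic forms. The cone of such forms is closed, which is a contradiction.

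(ii) Take $x_j=\sin\theta_j\prod_{i<j}\cos\theta_i$ for $j\le4$, $x_5=\prod_{i\le4}\cos\theta_i$, and $x_j=0$ for $j>5$. Then $\Phi^{[4]}=\mathsf q$, and the same contradiction follows.

(iii) Take $x_1=\cos\theta_1$, $x_2=\cos\theta_2$, and $x_j=0$ for $j>2$. Each component of $P_d$ is a polynomial in $x(\theta)$, possibly multiplied by one factor $\sin\theta_j$. Its quadratic Taylor part therefore has the form $a\theta_1^2+b\theta_2^2$, and Lemma 6.1 gives

$$\sum(a\theta_1^2+b\theta_2^2)^2\to\theta_1^2\theta_2^2 .$$

Thus $\sum a^2\to0$, $\sum b^2\to0$ and $2\sum ab\to1$. This contradicts the Cauchy–Schwarz inequality.

For the last statement, write $y=(x_1,x_2)$. Let $a_1,a_2,a_3$ be the unit vectors at angles $0,\pi/3,2\pi/3$, and put

$$q_i(y)=4\langle a_i,y\rangle^2-3\|y\|^2 .$$

Then $\max_iq_i\ge0$, and each $q_i$ has trace $-2$. Minimize $x_3$ subject to

$$
x_3-q_i(y)\ge0\ \ (i=1,2,3),\qquad 1-x_1^2\ge0,\qquad1-x_2^2\ge0,\qquad3-x_3\ge0 .
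$$

The optimal value is zero. At a minimizer, the direction $(-y,M)$ with $M$ large verifies MFCQ. We also have $x_3+6\succeq0$. As in (2.1), this gives $(3-x_3)(x_3+6)\succeq0$, and hence $36\succeq x_3^2$. So Assumption 2.1 holds.

Take $y=(\sin\theta_1,\sin\theta_2)$ and $x_3=\sum_{j=1}^3\sin^2\theta_j$. With $a_i^\perp$ a unit vector orthogonal to $a_i$,

$$x_3-q_i(y)=\sin^2\theta_3+4\langle a_i^\perp,y\rangle^2 .$$

The other three constraints become sums of terms $\cos^2\theta_j$.

The term $\sigma_i(x_3-q_i)$ of the certificate contributes $\sigma_i(0)\big(\|\theta\|^2-q_i(\theta_1,\theta_2)\big)$ to $\|P_d^{[1]}\|^2$. All remaining components of $P_d$ are even in $\theta_3$, so they contribute a positive semidefinite form $B_d(\theta_1,\theta_2)$. By Lemma 6.1,

$$B_d+\sum_{i=1}^3\sigma_i(0)\big(\|\theta\|^2-q_i\big)\to\|\theta\|^2 .$$

The coefficient of $\theta_3^2$ gives $\sum_i\sigma_i(0)\to1$. Hence $B_d-\sum_i\sigma_i(0)q_i\to0$. But the trace of this form is at least $2\sum_i\sigma_i(0)$, which tends to $2$. This is a contradiction. ∎

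**Remark 6.1.** Case (i) includes the ball and the simplex. Case (iii) is the example of Baldi and Slot [8], whose error is now determined to be $\Theta(r^{-4})$. The last statement shows that LICQ cannot be weakened to MFCQ in Theorem 4.1.

## 7 Conclusions

A linear system and a least squares correction reduce a constrained polynomial problem to the nonnegativity of one smooth function. From this reduction we obtained the exact worst-case order $r^{-4}$ of the Lasserre hierarchy under LICQ. The exact order under MFCQ is $r^{-2}$, and the same exponent holds, up to logarithms, for every Archimedean problem.

Two questions remain. We do not know whether the logarithm in Theorem 5.1 can be removed. In addition, our results concern fixed problem data as $r\to\infty$. We have not controlled the constants in terms of the dimension, so the theorems do not replace dimension-explicit bounds such as those of [5] when $r$ is comparable to $n$.

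## Appendix A The proofs in Section 3

**Proof of Lemma 3.2.** Let $S$ be the set of indices of the variables in which the functions are even. We use induction on $N$. For $N=0$, take $G_0=\sqrt F$. All constants below are uniform over $\mathcal F$.

*Step 1: a local scale.* Define

$$\delta(z)=\big(F(z)^2+|\nabla^2F(z)|^4\big)^{1/8},$$

using the Frobenius norm. The function $\delta^8$ is smooth and even in $z_i$ for $i\in S$. After multiplying the family by a constant, assume $\delta\le1$. At points where $\delta>0$,

$$
|\partial^\beta F|\le C\delta^{4-|\beta|}\qquad(|\beta|\le3). \tag{A.1}
$$

For $|\beta|=0,2$ this follows from the definition. For a unit vector $v$ and $0\le t\le2\delta$, Taylor's formula and $F(z\pm tv)\ge0$ give

$$\big|t\,\mathrm DF[v]+\tfrac{t^3}{6}\mathrm D^3F[v,v,v]\big|\le C\delta^4 .$$

Taking $t=\delta$ and $t=2\delta$, and then polarizing, proves (A.1) for $|\beta|=1,3$.

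*Step 2: localization.* Choose a smooth function $\psi$ supported in $[1/2,2]$ with $\sum_{l\in\mathbb Z}\psi(2^lt)^2=1$ for $t>0$. Choose an even $\chi\in C_c^\infty((-1,1))$ with $\sum_{k\in\mathbb Z}\chi(t-k)^2=1$. For a constant $\kappa\in(0,1)$ to be fixed later, define

$$
\varphi_{l,k}(z)=\psi(2^l\delta(z))\prod_{j=1}^N\chi(2^lz_j/\kappa-k_j),\qquad l\ge0,\quad k\in\mathbb Z^N .
$$

Then $F=\sum_{l,k}\varphi_{l,k}^2F$. Each point lies in at most $3\cdot2^N$ of the supports. For each $l$, only finitely many $\varphi_{l,k}$ are nonzero.

Fix a nonzero $\varphi_{l,k}$. Substitute $z=2^{-l}(\kappa k+y)$, and put

$$\tilde F(y)=2^{4l}F(z),\qquad\tilde\varphi(y)=\varphi_{l,k}(z).$$

The support of $\tilde\varphi$ lies in $\|y\|_\infty<\kappa$. Both functions are even in $y_i$ for $i\in S_k:=\{i\in S\mid k_i=0\}$.

The scale function of $\tilde F$ is $\tilde\delta(y)=2^l\delta(z)$, and it belongs to $[1/2,2]$ somewhere in this small cube. At that point, (A.1) bounds the derivatives of $\tilde F$ of order at most three. The derivatives of higher order are bounded everywhere, because $l\ge0$. By Taylor's formula, the derivatives of $\tilde F$ of each order are bounded on $[-1,1]^N$, independently of $l$, $k$ and $\kappa$.

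It follows that $\tilde\delta(0)^8\ge2^{-9}$ if $\kappa$ is small. It also follows that the derivatives of $\tilde\varphi$ are bounded in terms of $\kappa$, since $\psi(\tilde\delta)$ is a smooth function of $\tilde\delta^8$.

*Step 3: decomposition of one piece.* We claim that

$$
\tilde\varphi^2\tilde F=\sum_{l'\ge0}\|\tilde G_{l'}\|^2,\qquad \sup\|\partial^\beta\tilde G_{l'}\|\le C2^{l'(|\beta|-2)}\quad(|\beta|\le5), \tag{A.2}
$$

where the components are supported in $\operatorname{supp}\tilde\varphi$ and are admissible with respect to $S_k$. We choose a small threshold $b\le2^{-5}$ first, and then $\kappa$.

If $\tilde F(0)\ge b$, then $\tilde F\ge b/2$ on $\operatorname{supp}\tilde\varphi$ for small $\kappa$. The single function $\tilde\varphi\sqrt{\tilde F}$ proves (A.2).

Suppose that $\tilde F(0)<b$. Then $|\nabla^2\tilde F(0)|\ge1/8$. Nonnegativity and Taylor's formula give

$$
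\|\nabla\tilde F(0)\|\le C\sqrt b,\qquad \lambda_{\min}\big(\nabla^2\tilde F(0)\big)\ge-C\sqrt b .
$$

For the first bound, use a step of length $b^{1/2}$. For the second, add the expansions at two opposite steps of length $b^{1/4}$. If $b$ is small, the Hessian thus has trace at least $1/16$. Hence $\partial_j^2\tilde F(0)\ge c_1:=1/(16N)$ for some $j$.

There is a constant $t_0\in(0,1]$, independent of $b$ and $\kappa$, such that $\partial_j^2\tilde F\ge c_1/2$ on $[-t_0,t_0]^N$. Write $y=(y_j,y')$. Take $b$ and $\kappa$ so small that $2\kappa\le t_0$ and

$$|\partial_j\tilde F(0,y')|<c_1t_0/2\quad\text{for }\|y'\|_\infty\le2\kappa .$$

Then $\partial_j\tilde F(\cdot,y')$ has a unique zero $\xi(y')\in(-t_0,t_0)$. By the implicit function theorem, $\xi$ is smooth, with bounded derivatives of each order. By uniqueness, $\xi$ is even in $y_i$ for $i\in S_k\setminus\{j\}$, and $\xi\equiv0$ if $j\in S_k$.

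Taylor's formula in $y_j$ gives

$$
\tilde F(y)=\tilde F(\xi(y'),y')+(y_j-\xi(y'))^2H(y),
$$

where

$$H(y)=\int_0^1(1-t)\,\partial_j^2\tilde F\big(\xi+t(y_j-\xi),y'\big)\,dt\ge c_1/4 .$$

The function $H$ is even in $y_i$ for all $i\in S_k$. Therefore $\tilde\varphi\,(y_j-\xi)\sqrt H$ is admissible and has bounded derivatives. We include it in $\tilde G_0$.

Now multiply $\tilde F(\xi(y'),y')$ by a fixed nonnegative cutoff that is even in each variable, equals one for $\|y'\|_\infty\le\kappa$, and is supported in $\|y'\|_\infty<2\kappa$. The resulting functions of $N-1$ variables form finitely many families satisfying the hypotheses of the lemma, one for each set $S_k\setminus\{j\}$. Apply the induction hypothesis and multiply the resulting maps by $\tilde\varphi$. Leibniz's rule gives (A.2).

*Step 4: assembly.* In the original variables, put

$$G_{l,k,l'}(z)=2^{-2l}\tilde G_{l'}(2^lz-\kappa k).$$

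Then $\varphi_{l,k}^2F=\sum_{l'}\|G_{l,k,l'}\|^2$, and $\|\partial^\beta G_{l,k,l'}\|\le C2^{(l+l')(|\beta|-2)}$.

Keep only the indices $k$ with $k_i\ge0$ for all $i\in S$. For $i\in S\setminus S_k$, the support of $G_{l,k,l'}$ lies in $z_i>0$. Replace $G_{l,k,l'}$ by the sum of all its reflections in these variables. The reflected maps have disjoint supports, and their squares account exactly for the discarded indices. The new components are admissible with respect to $S$.

Let $G_L$ list all the resulting components with $l+l'=L$. There are finitely many of them, and at most $3\cdot2^N$ pieces contribute at any point. This proves (3.3). ∎

**Proof of Lemma 3.3.** We may assume $\varepsilon=1$. Let $\mathsf m$ be the distribution of $\cos\theta$ for uniform $\theta$, and put

$$
w(\theta)=\frac1{2d+1}\sum_{|k|\le d}e^{\mathrm ik\theta}. \tag{A.3}
$$

Then $w$ is real and even, $w(0)=1$, $|w|\le1$, and the mean of $w^2$ is $1/(2d+1)$. Define

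$$
W(\cos\theta,\cos\theta')=1-\big(1-w(\theta-\theta')\big)\big(1-w(\theta+\theta')\big).
$$

The right side is even in each angle, so $W$ is a polynomial of degree at most $2d$ in each variable. Moreover, $W(x,x)=1$ and $|W|\le|w(\theta-\theta')|+2|w(\theta+\theta')|$. Hence

$$\int W(x,y)^2\,d\mathsf m(y)\le\frac9{2d+1}\quad\text{for }|x|\le1 .$$

With the Chebyshev polynomials $T_k$, let

$$\Gamma(x,y)=1+2\sum_{k=1}^{3d}T_k(x)T_k(y).$$

This kernel reproduces polynomials of degree at most $3d$, and $\int\Gamma(x,y)^2d\mathsf m(y)\le6d+1$ for $|x|\le1$. If $\deg p\le d$, reproducing the polynomial $y\mapsto p(y)W(x,y)$ gives

$$
p(x)=\int p(y)W(x,y)\Gamma(x,y)\,d\mathsf m(y). \tag{A.4}
$$

Put $a=tW$ and $b=\Gamma/t$, where $t^2=2(2d+1)/3$. The polynomials

$$S_a(x)=\int a(x,y)^2d\mathsf m(y),\qquad S_b(x)=\int b(x,y)^2d\mathsf m(y)$$

are SOS, have degree at most $6d$, and are at most $6$ on $[-1,1]$.

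Write $A=\prod_ja(u_j,v_j)$ and $B=\prod_jb(u_j,v_j)$. Applying (A.4) in each variable gives $R(u)=\int R(v)AB\,d\mathsf m^{\otimes N}(v)$. Consequently,

$$
R(u)+\tfrac12\prod_jS_a(u_j)+\tfrac12\prod_jS_b(u_j)
=\tfrac12\int\Big[(A+R(v)B)^2+(1-R(v)^2)B^2\Big]d\mathsf m^{\otimes N}(v).
$$

Since $|R(v)|\le1$, the right side is SOS in $u$, of degree at most $6Nd$. Finally,

$$
6^N-\prod_jS_a(u_j)=\sum_j6^{N-j}\big(6-S_a(u_j)\big)\prod_{i<j}S_a(u_i).
$$

By (F1), this has the required form, and the same holds for $S_b$. Adding half of each of these two expressions to the preceding identity proves the lemma. ∎

## Appendix B The proof in Section 5

**Proof of Lemma 5.1.** We use a variant of Newman's construction [23]. Let $P(y)=\prod_{j=0}^\nu(y+2^{-j})^\nu$, and define polynomials $a$ and $b$ by

$$
a(y^2)=\frac{y\,(P(y)-P(-y))}{2P(0)},\qquad b(y^2)=\frac{P(y)+P(-y)}{2P(0)} .
$$

Their degrees are $O(\nu^2)$. The coefficients of $b$ are nonnegative, so on $[0,1]$,

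$$1\le b\le b(1)\le P(1)/P(0)=e^{O(\nu^3)} .$$

With $\varrho=P(-y)/P(y)$, we have

$$y-\frac{a(y^2)}{b(y^2)}=\frac{2y\varrho}{1+\varrho}.$$

If $0\le y\le2^{-\nu}$, then $0\le\varrho\le1$. If $2^{-\nu}\le y\le1$, then some $2^{-j}$ lies in $[y,2y]$, which gives $|\varrho|\le3^{-\nu}$. In both cases the displayed difference is at most $2^{1-\nu}$ in absolute value. Thus, with $\epsilon=2^{3-\nu}$,

$$
|tb^2-a^2|\le\epsilon b^2,\qquad a^2\le4b^2\qquad\text{on }[0,1]. \tag{B.1}
$$

Write $a_i=a(g_i)$ and $b_i=b(g_i)$. For $S\subseteq\mathcal I$, put $D_S=\prod_{i\in S}b_i^4$. Take $D_\nu=D_{\mathcal I}$ and $M_\nu=b(1)^{4m}$. By (2.1) and (F1), $b(1)^4\succeq b_i^4\succeq1$. Replacing the factors one at a time proves (i).

For (ii), multiples of the equality constraints already lie in $Q$. It therefore suffices to show, by induction on $S$, that every fixed $h=\sigma\prod_{i\in S}g_i$ satisfies

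$$D_S(h+C\epsilon)\succeq0 .$$

This is clear for $S=\emptyset$. Suppose that it holds for $h$, and let $i\notin S$. Put $e=g_ib_i^2-a_i^2$, so that

$$b_i^4g_ih=a_i^2b_i^2h+eb_i^2h .$$

By the induction hypothesis and (B.1),

$$D_Sa_i^2b_i^2h\succeq-C\epsilon D_Sa_i^2b_i^2\succeq-4C\epsilon D_Sb_i^4 .$$

Also $\epsilon^2b_i^4\succeq e^2$ by (B.1), and $C'\succeq1+h^2$ for a constant $C'$ by Assumption 2.1. Hence

$$
2\epsilon\,eb_i^2h=(e+\epsilon b_i^2h)^2-e^2-\epsilon^2b_i^4h^2\succeq-C'\epsilon^2b_i^4 .
$$

Multiply the last relation by $D_S/(2\epsilon)$ and add it to the preceding one. This gives

$$D_{S\cup\{i\}}\big(g_ih+(4C+C'/2)\epsilon\big)\succeq0,$$

which completes the induction. Multiplying by the remaining factors $b_j^4$ proves (ii). All degrees are $O(\nu^2)$. ∎

## Appendix C The proof in Section 6

**Proof of Lemma 6.1.** On the fundamental cube $\|\theta\|_\infty\le\pi$, the hypotheses give

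$$\|P_d(\theta)\|\le C\big(\|\theta\|_\infty^k+d^{-k}\big).$$

The function $w$ in (A.3) satisfies $|w(t)|\le\min\{1,\pi/((2d+1)|t|)\}$ for $|t|\le\pi$. Put $w_d(\theta)=\prod_jw(\theta_j)^k$. Then $w_dP_d$ has degree at most $(k+1)d$ in each variable, and its norm is at most $Cd^{-k}$ everywhere. By (F3),

$$\|\partial^\beta(w_dP_d)(0)\|\le C_\beta d^{|\beta|-k},\qquad|\partial^\beta w_d(0)|\le C_\beta d^{|\beta|}.$$

Since $w_d(0)=1$, Leibniz's rule and induction on $|\beta|$ give $\|\partial^\beta P_d(0)\|\le C_\beta d^{|\beta|-k}$. Thus, for $j\le2k$, the vector forms

$$A_j=d^{k-j}P_d^{[j]}$$

are bounded on the unit sphere, uniformly in $d$.

Now compare Taylor terms in $\Phi+\varepsilon_d=\|P_d\|^2$. Degree zero gives $\|A_0\|^2=d^{2k}\varepsilon_d\to0$. For $0<j<k$, degree $2j$ gives

$$\sum_{i+i'=2j}\langle A_i,A_{i'}\rangle=0 .$$

By induction on $j$, $\|A_j\|\to0$ uniformly on the unit sphere for every $j<k$. Degree $2k$ gives

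$$\sum_{i+i'=2k}\langle A_i,A_{i'}\rangle=\Phi^{[2k]} .$$

Every term except $\|A_k\|^2$ tends to zero. Since $A_k=P_d^{[k]}$, the lemma follows. ∎
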